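\documentclass[11pt]{amsart}
\usepackage{geometry,enumerate,amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\spt}{spt}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\allowdisplaybreaks

\title[Finitely many entropies suffice]{Finitely many entropies suffice for genuinely nonlinear $2\times2$ hyperbolic systems}
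\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Conservation laws, one space dimension, minimal entropy conditions, Liu entropy condition, compensated compactness, differential inclusion, regularizing effect.}
\subjclass[2020]{Primary 35L65; Secondary 35L40, 35B65, 35D30}

\begin{document}
\begin{abstract}
For a scalar conservation law with uniformly convex flux, one entropy inequality implies all the others. We prove a counterpart of this fact for bounded weak solutions of strictly hyperbolic, genuinely nonlinear $2\times2$ systems. For solutions of small oscillation, two entropy inequalities imply all the others, provided the two entropies satisfy an explicit differential inequality. For isentropic Euler one may use the energy and the energy plus a multiple of the velocity. For solutions of large oscillation, finitely many entropy inequalities suffice, under the Liu condition and a global condition on the Riemann invariants.

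In both settings the solutions form a compact class, belong to $B^{1/4}_{4,\infty}$ and have one-sided $L^1$ traces. The constitutive set associated with the finite family of entropies supports no nontrivial gradient Young measure, and so contains no $T_N$ configuration.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We study bounded weak solutions $U\colon\Omega\to\cV$ of a system of two conservation laws,
\begin{equation}\label{system}
\partial_tU+\partial_xf(U)=0 .
\end{equation}
Here $\Omega$ is an open subset of the $(t,x)$-plane, $\cV\subset\R^2$ is open and convex, and $f\colon\cV\to\R^2$ is smooth. An \emph{entropy pair} is a smooth map $\Phi=(\eta,q)$ with $\nabla q=\nabla\eta\,Df$. The corresponding entropy inequality is a sign condition on the \emph{entropy production},
\begin{equation}\label{ineq}
\mu_\Phi:=\dv\Phi(U)=\partial_t\eta(U)+\partial_xq(U)\le0 .
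\end{equation}

One has to decide for how many entropies \eqref{ineq} is imposed. For a scalar law with uniformly convex flux the choice does not matter. By the theorem of Panov \cite{Pa} and De Lellis--Otto--Westdickenberg \cite{DOW}, the inequality for one uniformly convex entropy implies it for all convex entropies.

For systems, what is known depends strongly on the choice. If all entropies are used, one has the compactness theorem of DiPerna \cite{Di83}, which builds on work of Tartar \cite{Ta}. One also has the regularity and trace results of Vasseur \cite{Va}, Golding \cite{Go}, Ancona--Marconi--Talamini \cite{AMT} and Talamini \cite{Tal}. Each of these proofs needs an infinite family of entropies. If only finitely many are used, the problem becomes a finite-dimensional differential inclusion, and convex integration might produce solutions with no regularity at all. Krupa and Sz\'ekelyhidi \cite{KS} stress this contrast, and single out the compactness of the solution class as the basic question.

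We show that the two notions of solution coincide once the finite family is well chosen. The general statements are in Section \ref{sec:main}. For gas dynamics they give the following.

\begin{theorem}\label{thm:gas}
Consider one of the following systems, and let $\eta_0$ be its mechanical energy:
\begin{itemize}
\item the $p$-system \eqref{psystem} with $p'<0$ and $p''\ne0$, where we set $\eta_1=uv$;
\item isentropic Euler \eqref{euler} with $\rho>0$, $P'>0$ and $(\rho P)''>0$, where we set $\eta_1=u$.
\end{itemize}
\begin{enumerate}[(i)]
\item Let $\varepsilon\neq0$. Every state is the center of a closed ball $K$ with the following property. A weak solution with values in $K$ which verifies \eqref{ineq} for $\eta_0$ and for $\eta_0+\varepsilon\eta_1$ verifies \eqref{ineq} for every entropy which is convex on $K$.
\item For every compact convex $K\subset\cV$ there are finitely many entropies, strictly convex on $K$, with the following property. A weak solution with values in $K$ which verifies \eqref{ineq} for these entropies verifies \eqref{ineq} for every entropy which is convex on $\cV$.
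\end{enumerate}
In both cases these solutions form a compact subset of $L^1_{\rm loc}$, are locally uniformly bounded in $B^{1/4}_{4,\infty}$, and have one-sided $L^1$ traces on every Lipschitz graph.
\end{theorem}

\subsection{Differential inclusions}

Let $K\subset\cV$ be compact and convex, with nonempty interior. By a pair \emph{on $K$} we mean an entropy pair defined near $K$. Linear combinations of constants and of the pairs $(U_i,f_i(U))$ are called \emph{trivial}. Let $E$ be a finite-dimensional space of pairs on $K$ which contains the trivial ones, and fix a basis $\Phi^{(1)},\dots,\Phi^{(n)}$ of $E$. As in Kirchheim--M\"uller--\v Sver\'ak \cite{KMS}, the \emph{constitutive set} $\mathcal K_E\subset\R^{n\times2}$ consists of the matrices with rows $\Phi^{(j)}(U)$, $U\in K$. After introducing stream functions, the equations $\mu_\Phi=0$, $\Phi\in E$, say that a gradient takes values in a rotated copy of $\mathcal K_E$.

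A gradient Young measure commutes with the $2\times2$ minors. If it is supported in $\mathcal K_E$, it therefore comes from a probability measure on $K$ whose averages $\av{\cdot}$ satisfy Tartar's relation
\begin{equation}\label{tartar}
\av{\det(\Phi,\Phi')}=\det(\av{\Phi},\av{\Phi'})\qquad\text{for all }\Phi,\Phi'\in E .
\end{equation}
Rank-one connections and $T_N$ configurations give solutions of \eqref{tartar} which are not Dirac masses.

With one entropy, $T_4$ and $T_5$ configurations were excluded for the $p$-system by Lorent--Peng \cite{LP2} and Johansson--Tione \cite{JT}. In \cite{KS}, $T_4$ configurations were excluded for a large class of systems. Recently Krupa \cite{Kr} excluded all $T_N$ configurations for the genuinely nonlinear $p$-system. He also found a $T_6$ configuration, and wild solutions, for a pressure law which is not genuinely nonlinear.

With two entropies, DiPerna \cite{Di85} showed for the $p$-system that solutions of \eqref{tartar} with small support are Dirac masses. Lorent and Peng gave another proof in \cite{LP1}. This is the closest earlier result we know. It gives compactness for small oscillations, but it does not control the production of any further entropy.

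\subsection{Hyperbolicity, entropies, shock waves}\label{sec:basic}

Throughout, \eqref{system} is strictly hyperbolic and genuinely nonlinear. The eigenvalues of $Df$ are $\lambda_1<\lambda_2$, and the right and left eigenvectors are normalized by
\[
r_i\cdot\nabla\lambda_i=1,\qquad l_i\cdot r_j=\delta_{ij}.
\]
Every entropy satisfies $D^2\eta(r_1,r_2)=0$.

\subsubsection{Riemann invariants}
Locally there are coordinates $(w,z)$ for which $\nabla w$ and $\nabla z$ are positive multiples of $l_1$ and $l_2$. In these coordinates $\partial_w\lambda_1>0$ and $\partial_z\lambda_2>0$, and entropy pairs are the solutions of $q_w=\lambda_1\eta_w$, $q_z=\lambda_2\eta_z$. Eliminating $q$ gives
\begin{equation}\label{goursat}
(\lambda_2-\lambda_1)\eta_{wz}=(\partial_z\lambda_1)\eta_w-(\partial_w\lambda_2)\eta_z .
\end{equation}
A \emph{Riemann rectangle} is a compact set $\cR\subset\cV$ which such coordinates, defined near $\cR$, map onto a product of two intervals.

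On $\cR$ one can solve \eqref{goursat} with arbitrary smooth data on the two coordinate lines through a point $V$ (the Goursat problem). Hence the seven numbers
\begin{equation}\label{jets}
\eta(V),\quad\nabla\eta(V),\quad D^2\eta(V)(r_i,r_i),\quad D^3\eta(V)(r_i,r_i,r_i)\qquad(i=1,2)
\end{equation}
can be prescribed freely.

\subsubsection{Shocks}
A \emph{shock} is a triple $(U_-,U_+,\sigma)$ with $U_-\ne U_+$ and $f(U_+)-f(U_-)=\sigma(U_+-U_-)$. Its dissipation for the pair $\Phi$ is
\[
\cD_\Phi(U_-,U_+,\sigma)=q(U_+)-q(U_-)-\sigma\big(\eta(U_+)-\eta(U_-)\big).
\]
Suppose it is the endpoint of a $C^1$ arc of shocks $(U_-,S(s),\sigma(s))$, $0<s\le s_0$, with $S(0)=U_-$. Lax's formula (see \cite{Lax}, or the appendix of \cite{KS}) states that
\begin{equation}\label{lax}
\cD_\Phi=\int_0^{s_0}\sigma'(s)\Big[\eta(U_-)-\eta(S(s))-\nabla\eta(S(s))\cdot(U_--S(s))\Big]ds .
\end{equation}

\begin{definition}[Liu condition]
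The system verifies the \emph{Liu condition on $K$} if every shock with $U_\pm\in K$ is the endpoint of such an arc in $\cV$ along which $\sigma$ is strictly monotone.
\end{definition}

By genuine nonlinearity, weak shocks always lie on such arcs. These arcs have bounded curvature and length comparable to $|U_+-U_-|$, and $|\sigma'|$ is comparable to $1$ in the arclength parameter; see \cite[Chapter VIII]{Da}.

\subsection{Plan for the paper}
Section \ref{sec:main} contains the hypotheses and the main theorems. In Section \ref{sec:systems} we check the hypotheses for concrete systems and deduce Theorem \ref{thm:gas}. Section \ref{sec:reg} shows that finitely many entropy productions control the size of all the others. Section \ref{sec:sign} determines their sign. Three general lemmas on planar vector fields are proved in the Appendix.

\section{Main Theorems: finitely many entropies under Hypotheses $(\cH1)$ or $(\cH2)$}\label{sec:main}

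\subsection{Hypotheses $(\cH1)$ and $(\cH2)$}

The first set of hypotheses concerns two entropies near a state $U_*$.

\medskip\noindent\textbf{Hypotheses $(\cH1)$}
\begin{enumerate}[(i)]
\item $\Phi_0=(\eta_0,q_0)$ and $\Phi_1=(\eta_1,q_1)$ are entropy pairs near $U_*$, and $D^2\eta_0(U_*)>0$.
\item The ratios $\theta_i=D^2\eta_1(r_i,r_i)/D^2\eta_0(r_i,r_i)$ satisfy, at $U_*$, $\theta_1\ne\theta_2$ and
\begin{equation}\label{cond}
\frac{|(r_1\cdot\nabla\theta_1)(r_2\cdot\nabla\theta_2)|}{(\theta_1-\theta_2)^2}
<3\,\frac{|(r_1\cdot\nabla\lambda_1)(r_2\cdot\nabla\lambda_2)|}{(\lambda_1-\lambda_2)^2}.
\end{equation}
\end{enumerate}
Condition \eqref{cond} does not depend on the normalization of the $r_i$.

\begin{theorem}[Two entropies suffice for small oscillation]\label{thm:two}
Assume $(\cH1)$, and let $K$ be a sufficiently small closed ball centered at $U_*$. Let $U\colon\Omega\to K$ be a weak solution such that $\mu_{\Phi_0}\le0$ and $\mu_{\Phi_1}$ is a Radon measure (for instance, $\mu_{\Phi_1}\le0$). Then $\mu_\Phi\le0$ for every pair $\Phi$ whose entropy is convex on $K$.
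\end{theorem}

The second set of hypotheses involves no smallness.

\medskip\noindent\textbf{Hypotheses $(\cH2)$}
\begin{enumerate}[(i)]
\item $K$ is compact and convex, with nonempty interior.
\item $K$ is contained in the interior of a Riemann rectangle $\cR$.
\end{enumerate}

\begin{theorem}[Finitely many entropies suffice in the large]\label{thm:large}
Assume $(\cH2)$ and the Liu condition on $K$. Let $\eta_0$ be an entropy on $\cV$ with $D^2\eta_0>0$. There are entropies $\eta_1,\dots,\eta_n$, strictly convex on $K$, such that every weak solution $U\colon\Omega\to K$ which verifies \eqref{ineq} for $\eta_0,\dots,\eta_n$ verifies \eqref{ineq} for every convex entropy on $\cV$.
\end{theorem}

\subsection{Finitely many productions control all the others}

Both theorems follow from a statement which assumes neither a sign nor the Liu condition.

\begin{theorem}\label{thm:main}
Under $(\cH1)$, let $K$ be a sufficiently small closed ball centered at $U_*$, and let $E$ be spanned by $\Phi_0$, $\Phi_1$ and the trivial pairs. Under $(\cH2)$, let $E$ be a suitable finite-dimensional space of pairs, depending only on $f$, $K$ and $\cR$. Then:
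\begin{enumerate}[(a)]
\item Every probability measure on $K$ satisfying \eqref{tartar} is a Dirac mass. In particular, $\mathcal K_E$ contains no rank-one connection and no $T_N$ configuration.
\end{enumerate}
Let $U\colon\Omega\to K$ be a weak solution such that $\mu_\Phi$ is a Radon measure for all $\Phi\in E$, and set $\mu=\sum_j|\mu_{\Phi^{(j)}}|$.
\begin{enumerate}[(a)]\setcounter{enumi}{1}
\item For $\Omega''\Subset\Omega'\Subset\Omega$ and small $\xi\in\R^2$, with $C$ independent of $U$,
\[
\int_{\Omega''}|U(y+\xi)-U(y)|^4\,dy\le C\big(1+\mu(\Omega')\big)|\xi| .
\]
\item For every pair $\Phi$ on $K$, $\mu_\Phi$ is a Radon measure and $|\mu_\Phi|\le C\|\Phi\|_{C^3(K)}\,\mu$.
\item If $\Gamma\subset\Omega$ is a Lipschitz graph, in any direction, then at $\cH^1$-a.e.\ point of $\Gamma$ the map $U$ has a Lebesgue value from each side of $\Gamma$.
\item For $\mu$-a.e.\ $y$ there are a number $c(y)>0$ and a shock $(U_-,U_+,\sigma)(y)$ with states in $K$ such that, for every pair $\Phi$ on $K$,
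\[
\mu_\Phi=c\,\cD_\Phi(U_-,U_+,\sigma)\,\mu .
\]
\end{enumerate}
\end{theorem}

\begin{remark}\hfill
\begin{itemize}
\item If $\mu_\Phi\le0$, its local mass is bounded in terms of $\sup_K|\Phi|$. So by (b), the solutions verifying the two inequalities of Theorem \ref{thm:two}, or those of Theorem \ref{thm:large}, form a compact subset of $L^1_{\rm loc}$. The power of $|\xi|$ in (b) is attained by a single shock.
\item The traces in (d) are weaker than the Strong Trace Property discussed in \cite{Kr}.
\item We do not treat a single entropy, and we make no claim about uniqueness. The number $n$ in Theorem \ref{thm:large} is not explicit. We do not know whether \eqref{cond} is necessary.
\end{itemize}
\end{remark}

\subsection{Comparison with earlier methods}

For Burgers' equation, the div--curl identity for one entropy produces the positive quantity $(u-u')^4$, and this gives (b); see Golse \cite{Gol} and Golse--Perthame \cite{GP}. For a system the same identity contains indefinite terms which couple the two families. We let the entropies depend on a mollification of $U$ at a larger scale, and remove the coupling terms by using that the two families are transversal. The underlying moment inequality is in the spirit of \cite{Di85}.

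Part (c) rests on a cancellation: the error made by replacing an entropy with its second-order approximation from $E$ is quartic, not cubic, in the oscillation of $U$. For the eikonal equation, Lamy--Lorent--Peng \cite{LLP} used commutator estimates to pass from two conserved entropies to all entropies.

For (d) and (e) we borrow several ideas and prove the versions we need. Lemma \ref{lem:rigid}(ii) is the Liouville theorem of \cite{AMT}. Traces for solutions with all productions finite are studied in \cite{Tal}. The blow-up at points of positive density follows \cite{DOW2}. Lemma \ref{lem:cross} adapts Marconi's no-crossing argument for Burgers' equation \cite{Ma}.

\section{Systems verifying Hypotheses $(\cH1)$ or $(\cH2)$}\label{sec:systems}

\subsection{General systems}
Given $U_*$ and any entropy $\eta_0$ with $D^2\eta_0(U_*)>0$, there is a second entropy for which $(\cH1)$ holds. Indeed, by \eqref{jets} we can choose $\eta_1$ with $\theta_1=1$, $\theta_2=2$ and $r_1\cdot\nabla\theta_1=0$ at $U_*$. This $\eta_1$ is strictly convex near $U_*$. Thus Theorem \ref{thm:two} applies to every strictly hyperbolic, genuinely nonlinear $2\times2$ system.

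\subsection{$p$-system}
Consider
\begin{equation}\label{psystem}
\partial_tv-\partial_xu=0,\qquad\partial_tu+\partial_xp(v)=0,
\end{equation}
with $\eta_0=u^2/2-\int^vp$ and $\eta_1=uv$. If $S=D^2\eta_1$, then $S^2=I$ and $f=-S\nabla\eta_0$. Hence $\eta_1$ is an entropy, $D^2\eta_0\,r_i=-\lambda_iSr_i$, and $\theta_i=-1/\lambda_i$. The two fractions in \eqref{cond} are therefore equal, and $(\cH1)$ holds at every state. The same computation covers all genuinely nonlinear systems with $f=\pm S\nabla\eta_0$ and $D^2\eta_0>0$, the class considered in \cite[Section 3.1]{KS}.

The shock speed satisfies $\sigma^2=-(p(v)-p(v_-))/(v-v_-)$, so $p''\ne0$ gives the Liu condition. The Riemann invariants are $u\pm\int^vc$ with $c=\sqrt{-p'}$. Given $K$, redefine $c$ away from the range of $v$ in $K$, so that it is defined on $\R$, has $c'\ne0$ and is bounded below by a positive constant. The Riemann invariants then map $\R^2$ onto $\R^2$, and $(\cH2)$ holds for the modified system.

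\subsection{Isentropic Euler}
Consider, in the variables $(\rho,\rho u)$,
\begin{equation}\label{euler}
\partial_t\rho+\partial_x(\rho u)=0,\qquad\partial_t(\rho u)+\partial_x(\rho u^2+P(\rho))=0,
\end{equation}
and let $c=\sqrt{P'}$. The velocity $\eta_1=u$ is an entropy, with flux $u^2/2+\int^\rho P'(s)s^{-1}ds$. The Hessians of the energy and of $\eta_1$ are $\rho\,du^2+c^2\rho^{-1}d\rho^2$ and $-2\rho^{-1}d\rho\,du$.

Along the eigenvector $(d\rho,du)=(1,\pm c/\rho)$ we find $\lambda=u\pm c$ and $\theta=\mp1/(\rho c)$. Both fractions in \eqref{cond} equal $((\rho c)')^2/(2\rho c)^2$, and $2c(\rho c)'=(\rho P)''>0$. So $(\cH1)$ holds at every state.

For the Liu condition see \cite[Section 3.3]{KS}. The Riemann invariants are $u\pm\int^\rho c(s)s^{-1}ds$. Given $K$, redefine the increasing function $\rho c$ away from the range of $\rho$ in $K$, so that it has a positive limit at $0$ and is linear near $\infty$. The modified system verifies $(\cH2)$.

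\begin{proof}[Proof of Theorem \ref{thm:gas}]
Part (i) is Theorem \ref{thm:two}. The conclusions of Theorem \ref{thm:main} involve $f$ only near $K$, so they pass from the modified systems to the original ones. Part (ii) then follows as in the proof of Theorem \ref{thm:large}. The last assertion follows from (b) and (d).
\end{proof}

\section{Proof that the Hypotheses imply compactness and regularity}\label{sec:reg}

We write $y=(t,x)$. Under $(\cH1)$ we first restrict to a ball contained in the interior of a Riemann rectangle $\cR$. The constants in Sections \ref{sec:quartic} and \ref{sec:b} remain valid when this ball is shrunk further.

\subsection{Preliminaries}

Let $\cE$ be the space of entropy pairs on $\cR$. Let $\cE^+_v$ and $\cE^-_v$ consist of the pairs vanishing on $\{w\le v\}$ and on $\{w\ge v\}$, respectively. For $\varepsilon>0$ let
\[
\cP^\pm(v,\varepsilon)=\Big\{\Phi\in\cE_v^\pm:\ \eta>0\ \text{ and }\ 0<\pm\big(\lambda_1-q/\eta\big)\le\varepsilon\ \text{ on }\{\pm(w-v)>0\}\Big\}.
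\]
These are one-sided versions of Lax's entropies; compare \cite{Lax,Se}. Everything said about $w$ has an analogue for $z$.

Fix $z_0$, and let $g$ be smooth with $g(v)=0$. Consider the pair which vanishes on $\{w=v\}$ and has $\eta(\cdot,z_0)=g$. Riemann's representation formula for \eqref{goursat}, integrated by parts once, gives the first of the identities
\begin{equation}\label{riemann}
\eta(w,z)=P_0(w,z)g(w)+\int_v^wP_1(w,z,s)g(s)\,ds,\qquad
\lambda_1\eta-q=\int_v^w(\eta\,\partial_w\lambda_1)(s,z)\,ds .
\end{equation}
Here $P_0>0$ and $P_1$ are smooth and independent of $v$ and $g$. The second identity follows from $q_w=\lambda_1\eta_w$. In particular $\sup|\Phi|\le C\sup|g|$.

\begin{lemma}\label{lem:onesided}
The span of $\cP^\pm(v,\varepsilon)$ is dense in $\cE_v^\pm$ for the uniform norm.
\end{lemma}

\begin{proof}
We treat the sign $+$. Take $g=e^{\kappa w}h(w)$, where $h$ is smooth, nondecreasing, and vanishes exactly for $w\le v$. Then $\int_v^wg\le g(w)/\kappa$. For large $\kappa$, independent of $h$, \eqref{riemann} gives $\frac12P_0g\le\eta\le2P_0g$ and $0<\lambda_1\eta-q\le C\eta/\kappa$ on $\{w>v\}$. For fixed $\kappa$, differences of such $g$ are dense among the continuous functions vanishing for $w\le v$.
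\end{proof}

\begin{lemma}\label{lem:point}
Let $\ell$ be a linear functional on $\cE$, bounded for the uniform norm. Suppose that for every $v$ it vanishes on $\cE_v^+$ or on $\cE_v^-$, and that the same holds for $z$. Then $\ell(\Phi)=m\cdot\Phi(\bar U)$ for some $m\in\R^2$ and $\bar U\in\cR$.
\end{lemma}

\begin{proof}
Let $\bar w$ be the infimum of the levels $v\in w(\cR)$ such that $\ell=0$ on $\cE_v^+$. Then $\ell$ vanishes on $\cE^+_v$ for $v>\bar w$ and on $\cE_v^-$ for $v<\bar w$. Approximating the datum $g$ by data which vanish near $\bar w$, we see that $\ell$ annihilates every pair vanishing on $\{w=\bar w\}$. Define $\bar z$ in the same way and put $\bar U=(\bar w,\bar z)$. By the Goursat problem, $\Phi-\Phi(\bar U)$ is the sum of a pair vanishing on $\{w=\bar w\}$ and a pair vanishing on $\{z=\bar z\}$.
\end{proof}

For levels $v<v'$ in the interior of $w(\cR)$, choose $\Phi^-\in\cP^-(v,1)$ and $\Phi^\flat\in\cP^+(v,1)$. On $\{w\ge v'\}$ we have $q^\flat/\eta^\flat\le\lambda_1-2\varepsilon$ for some $\varepsilon>0$. Choose $\Phi^\sharp\in\cP^+(v',\varepsilon)$. Then, with constants $c,C>0$,
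\begin{equation}\label{triple}
\det(\Phi^\flat,\Phi^\sharp)\ge c\,\eta^\sharp,\qquad\eta^\sharp\le C\eta^\flat\qquad\text{on }\cR .
\end{equation}
Exchanging the roles of large and small $w$ gives a mirror triple, for which the determinant has the opposite sign. Let $\cT$ be the countable set of pairs in these triples, for all rational levels of $w$ and of $z$.

A bounded vector field $F=(\rho,j)$ is called \emph{forward} if $|j|\le A\rho$ for some constant $A>0$. If $\Phi\in\cP^\pm(v,\varepsilon)$, then $\Phi(U)$ is forward.

Let $F\ne0$ be forward and divergence-free on $\R^2$, with stream function $\psi$, so that $\psi_x=\rho$ and $\psi_t=-j$. For $\inf\psi<s<\sup\psi$, the \emph{streamline} $\gamma_s(t)=\min\{x:\psi(t,x)\ge s\}$ is $A$-Lipschitz on $\R$ and satisfies $\psi(t,\gamma_s(t))=s$. The map $(t,s)\mapsto(t,\gamma_s(t))$ sends $dt\,ds$ to $\rho\,dt\,dx$. So the chain rule holds a.e.\ along a.e.\ streamline. If $\tilde\psi$ is the stream function of another bounded divergence-free field $\tilde F$, this gives
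\begin{equation}\label{stream}
\frac{d}{dt}\tilde\psi(t,\gamma_s(t))=\frac{\det(\tilde F,F)}{\rho}\qquad\text{for a.e. }(t,s).
\end{equation}

\begin{lemma}\label{lem:rigid}
Consider measurable maps with values in $\cR$.
\begin{enumerate}[(i)]
\item Suppose that for each $\Phi\in\cT$ the productions $\dv\Phi(U_k)$ are, for large $k$, locally bounded as measures. Then $(U_k)$ is precompact in $L^1_{\rm loc}$.
\item If $\dv\Phi(U)=0$ in $\R^2$ for all $\Phi\in\cT$, then $U$ is constant.
\item For every $\delta>0$ there are $A\ge2$ and a finite set $\cT_\delta\subset\cT$ such that
\[
\sum_{\Phi\in\cT_\delta}|\mu_\Phi|(B_{Ar})\le\frac rA\quad\Longrightarrow\quad\fint_{B_{2r}}\Big|U-\fint_{B_{2r}}U\Big|^4\le\delta .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) This is DiPerna's theorem. By Murat's lemma and the div--curl lemma \cite{Ta,Mu}, the Young measure satisfies \eqref{tartar} for pairs in $\cT$. Suppose it charges both $\{w<v\}$ and $\{w>v'\}$, with $v<v'$ rational. Since $\det(\Phi^-,\Phi^\flat)=\det(\Phi^-,\Phi^\sharp)=0$, both $\av{\Phi^\flat}$ and $\av{\Phi^\sharp}$ are parallel to $\av{\Phi^-}\ne0$. Hence $\av{\det(\Phi^\flat,\Phi^\sharp)}=0$, which contradicts \eqref{triple}. The same argument applies to $z$.

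(ii) Suppose $\{w(U)<v\}$ and $\{w(U)>v'\}$ have positive measure, and let $\psi^-,\psi^\flat,\psi^\sharp$ be the stream functions. By \eqref{stream}, there is a streamline $\gamma^-$ of $\psi^-$ along which $\psi^\flat$ and $\psi^\sharp$ have constant values $s^\flat$ and $s^\sharp$. There is also a streamline $\gamma$ of $\psi^\sharp$, at a level different from $s^\sharp$, along which $d\psi^\flat/dt\ge c$. At some time $t$ we have $\psi^\flat(t,\gamma(t))=s^\flat=\psi^\flat(t,\gamma^-(t))$. Since $0\le\psi^\sharp_x\le C\psi_x^\flat$, this forces $\psi^\sharp(t,\gamma(t))=s^\sharp$, a contradiction.

(iii) Scale to $r=1$, and suppose the claim fails along $A\to\infty$ and finite sets exhausting $\cT$. By (i) the counterexamples converge, along a subsequence, to a nonconstant map. This contradicts (ii).
\end{proof}

\subsection{A quartic inequality}\label{sec:quartic}

\begin{lemma}\label{lem:family}
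There are a finite-dimensional space $E_0$ containing the trivial pairs, smooth maps $K\ni V\mapsto\Phi_V^i=(\eta^i_V,q^i_V)\in E_0$ for $i=1,2$, and constants $c_*>0$, $0<\tau<1$, such that
\[
\Phi^i_V(V)=0,\qquad\nabla\eta_V^i(V)=0,\qquad D^2\eta_V^i(V)=l_i\otimes l_i,
\]
and
\begin{equation}\label{gcond}
c_*^3g_1^2+c_*^{-3}g_2^2\le24\tau\quad\text{on }K .
\end{equation}
Here $g_i(V)=2(\lambda_j-\lambda_i)D^3\eta^i_V(V)(r_j,r_j,r_j)$ with $j\ne i$. Under $(\cH1)$ we can take $E_0=E$.
\end{lemma}

\begin{proof}
Under $(\cH2)$, compactness of $K$ gives a finite-dimensional $E_0$ on which the linear map \eqref{jets} is onto $\R^7$ for every $V\in K$. A right inverse which is smooth in $V$ gives families with $g_1=g_2=0$.

Under $(\cH1)$, put $n_i=D^2\eta_0(r_i,r_i)$ and let
\[
\eta^i_V=\frac{\eta_1-\theta_j(V)\eta_0}{\big((\theta_i-\theta_j)n_i\big)(V)}-\text{(its affine part at $V$)}.
\]
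We have $D^2(\eta_1-\theta_j(V)\eta_0)(r_j,r_j)=(\theta_j-\theta_j(V))n_j$. Differentiate this along $r_j$ at $V$, and use $D^2\eta^i_V(V)r_j=0$. The result is
\[
g_i=2\,\frac{\lambda_j-\lambda_i}{\theta_i-\theta_j}\,\frac{n_j}{n_i}\,r_j\cdot\nabla\theta_j .
\]
So \eqref{cond} says that $|g_1g_2|<12$ at $U_*$. The infimum over $c_*$ of the left side of \eqref{gcond} is $2|g_1g_2|$. Hence \eqref{gcond} holds on a small ball.
\end{proof}

For $U,V\in K$ write $U-V=a_1r_1(V)+a_2r_2(V)$. With $\lambda_i=\lambda_i(V)$, define $G_i$, $H_i$ and the scalars $e_i,h_i,k_i$ by
\begin{equation}\label{GH}
\begin{aligned}
G_i&=\big(l_i(V)\cdot(U-V),\ l_i(V)\cdot(f(U)-f(V))\big)=(a_i,\ \lambda_ia_i+e_i),\\
H_i&=\Phi^i_V(U)=(h_i,\ \lambda_ih_i+k_i).
\end{aligned}
\end{equation}
Abbreviate $a=a_1$, $b=a_2$ and $O_p=O(|U-V|^p)$. For some smooth $\alpha(V)$ and $\beta(V)$,
\begin{equation}\label{expand}
e_1=\frac{a^2}2+\alpha ab+\beta b^2+O_3,\qquad h_1=\frac{a^2}2+O_3,\qquad
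k_1=\frac{a^3}3+\frac\alpha2a^2b+\frac{g_1}{12}b^3+O_4 .
\end{equation}
The first formula uses $l_1\cdot D^2f(r_1,r_1)=r_1\cdot\nabla\lambda_1=1$. For the third, $\nabla q=\nabla\eta\,Df$ gives $\partial_ak_1=a(a+\alpha b)+O_3$, and also $\partial_bk_1=g_1b^2/4+O_3$ on $\{a=0\}$. The formulas for $i=2$ are symmetric.

\begin{lemma}\label{lem:moment}
Let $U,V$ be $K$-valued random variables, with expectation $\av{\cdot}$, and let $V_0\in K$. Suppose $|U-V|+|V-V_0|\lesssim d\lesssim1$ and $\av{d^5}^{1/5}\lesssim N\lesssim1$. Suppose also that, for some $\varrho\ge0$,
\begin{equation}\label{cov}
|\Cov(a^j,b^k)|\lesssim N^{j+k+1}+\varrho\qquad\text{for }j,k\in\{1,2\}.
\end{equation}
Let $Q_i=\Cov(a_i,k_i)-\Cov(h_i,e_i)$ and $M_{jk}=\av{(a-\av a)^j(b-\av b)^k}$. Then
\[
c\,(M_{40}+M_{04})\le c_*Q_1+c_*^{-1}Q_2+C(N^5+\varrho).
\]
\end{lemma}

\begin{proof}
Write $\simeq$ for equality up to $O(N^5+\varrho)$. Freezing the coefficients in \eqref{expand} at $V_0$ gives
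\begin{align*}
Q_1\simeq{}&\tfrac13\Cov(a,a^3)-\tfrac14\Cov(a^2,a^2)+\tfrac{g_1}{12}\Cov(a,b^3)\\
&+\tfrac\alpha2\big(\av{a^2}\Cov(a,b)-\av a\Cov(a^2,b)\big)-\tfrac\beta2\Cov(a^2,b^2).
\end{align*}
The first two terms add up to $(M_{40}+3M_{20}^2)/12$. The second line is $\simeq0$ by \eqref{cov}. Expanding the centered moments and using \eqref{cov} again, we get $\Cov(a,b^3)\simeq M_{13}$ and $M_{22}\simeq M_{20}M_{02}$. Thus
\[
12Q_1\simeq M_{40}+3M_{20}^2+g_1M_{13},\qquad12Q_2\simeq M_{04}+3M_{02}^2+g_2M_{31}.
\]
Now $M_{13}^2\le M_{04}M_{22}$ and $M_{31}^2\le M_{40}M_{22}$. So Young's inequality and \eqref{gcond} give
\[
|c_*g_1M_{13}|+|c_*^{-1}g_2M_{31}|\le\tau\big(c_*M_{40}+c_*^{-1}M_{04}\big)+6M_{22}.
\]
Finally, $6M_{22}\simeq6M_{20}M_{02}\le3c_*M_{20}^2+3c_*^{-1}M_{02}^2$, and $\tau<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
Take $V=V_0=\av U$, $d=|U-V|$ and $N=\av{d^5}^{1/5}$. Relation \eqref{tartar} for one of $G_1,H_1$ and one of $G_2,H_2$ gives \eqref{cov} with $\varrho=0$, because $\lambda_1\ne\lambda_2$. For $G_i$ and $H_i$ it gives $Q_i=0$. By Lemma \ref{lem:moment}, $\av{d^4}\le C\av{d^5}$. So the measure is a Dirac mass if its support has diameter less than $1/C$.

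Under $(\cH1)$ this holds once $K$ is small. Under $(\cH2)$ we include in $E$, besides $E_0$, the triples for consecutive levels of a fine grid. The argument for Lemma \ref{lem:rigid}(i) then shows that the support is small.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(b)}\label{sec:b}

Fix a Lipschitz function $\zeta\ge0$ with compact support in $\Omega'$. Let $\delta_\xi U=U(\cdot+\xi)-U$ and
\[
D_p(r)=\sup_{|\xi|\le r}\int\zeta\,|\delta_\xi U|^p\,dy .
\]
We work with two scales, $r$ and $R=Lr$, where $L$ is large.

We will often replace $\zeta(y)$ by $\zeta(y+O(R))$ in the integral of a bounded function which tends to $0$ in $L^1_{\rm loc}$, or in a term $r\int\cdots d\mu$. For fixed $L$ this costs $o(r)$. Every term written $o(r)$ below is also bounded by $C(\zeta,L)(1+\mu(\Omega'))r$, uniformly in $U$. Splitting increments into shorter ones gives
\begin{equation}\label{doubling}
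D_p(Ar)\le C_AD_p(r)+o(r),\qquad
D_p(r)\le C\int\zeta(y)\fint_{B_r(y)}\fint_{B_r(y)}|U(y')-U(y'')|^p+o(r).
\end{equation}

Let $V$ be the mollification of $U$ by a smooth probability kernel at scale $R$, supported in $B_R$. It takes values in $K$. Set
\[
d(y)=\Big(\fint_{B_{3R}(y)}|U-U(y)|^2\Big)^{1/2}.
\]
Then $\int\zeta d^p\lesssim D_p(R)+o(r)$ for $p=4,5$. Moreover,
\begin{equation}\label{moll}
|U-V|\lesssim d,\qquad\sup_{B_{2R}(y)}|\nabla V|\lesssim\frac{d(y)}R,\qquad|\partial_tV+\partial_xf(V)|\lesssim\frac{d^2}R .
\end{equation}
For the last bound, note that by \eqref{system} its left side is the size of the integral of $f(U)-f(V(y))-Df(V(y))(U-V(y))$ against the $x$-derivative of the kernel.

\begin{proposition}\label{prop:quartic}
There is $C_1$, independent of $L$, $\zeta$ and $U$, such that for large $L$,
\[
D_4(r)\le C_1L^{-4/3}D_4(Lr)+C_1D_5(Lr)+C_1r\int\zeta\,\omega_r\,d\mu+o(r).
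\]
Here $\omega_r(y)=\big(\fint_{B_{Cr}(y)}d\big)^{1/5}$. Only the productions of pairs in $E_0$ are used.
\end{proposition}

\begin{proof}
Call \emph{harmless} any term bounded by averages of expressions
\[
CL^{-1}d^3\big(|\delta U|+L^{-1}d\big).
\]
Here each factor $d$ is evaluated at some point $y+O(r)$, and $\delta$ denotes the difference between two such points. By Young's inequality and \eqref{doubling}, for every $\varepsilon>0$ the integral of a harmless term against $\zeta$ is at most
\begin{equation}\label{harmless}
\varepsilon D_4(r)+C_\varepsilon L^{-4/3}D_4(R)+o(r).
\end{equation}

\medskip\noindent\underline{Step 1: the fields.}
Insert $U(y)$ and $V(y)$ in \eqref{GH}. By \eqref{moll}, differences between points at distance $O(r)$ satisfy
\begin{equation}\label{diffs}
|\delta V|\lesssim d/L,\qquad|\delta G_i|\lesssim|\delta U|+d/L,\qquad|\delta H_i|\lesssim d\,(|\delta U|+d/L).
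\end{equation}
We claim that
\begin{equation}\label{divs}
|\dv G_i|\lesssim d^2/R,\qquad|\dv H_i|\lesssim\mu+d^3/R .
\end{equation}
The first bound follows from \eqref{system} and \eqref{moll}.

For the second, write $\Phi^i_V$ in a basis of $E_0$ and use the product rule. This gives a measure bounded by $C\mu$, plus $\sum_m(\partial_{V_m}\Phi^i_V)(U)\cdot\nabla V_m$. The pair $\partial_{V_m}\Phi^i_V$ vanishes at $V$, and its entropy has gradient $-(l_i)_ml_i$ there. So the sum equals
\[
-a_i\,l_i\cdot(\partial_tV+\lambda_i\partial_xV)+O(d^3/R).
\]
Since $\lambda_il_i\cdot\partial_xV=l_i\cdot\partial_xf(V)$, this is $O(d^3/R)$ by \eqref{moll}.

\medskip\noindent\underline{Step 2: a pointwise lower bound.}
Fix $y_0$ and let $V_0=V(y_0)$. Introduce characteristic coordinates by
\[
y=y_0+rs_1\big(1,\lambda_1(V_0)\big)+rs_2\big(1,\lambda_2(V_0)\big),\qquad s\in(-2,2)^2,
\]
and call the resulting parallelogram $\Pi$. Let $\av{\cdot}$ be the average with weight $\varphi(s_1)\varphi(s_2)$, where $\varphi$ is as in Lemma \ref{lem:trans}. Put $N=(\fint_\Pi d^5)^{1/5}$ and $m=\mu(\Pi)/r$.

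In these coordinates, $G_1$ and $2H_1$ have components $(a^j+O(d^{j+1}),\,O(d^{j+1}))$, with $j=1$ and $j=2$ respectively. By \eqref{divs}, their divergences in the variables $s$ have mass $O(N^{j+1}+m)$. The same holds for $G_2$ and $2H_2$, with $b$ in place of $a$ and the components exchanged. Lemma \ref{lem:trans} therefore gives \eqref{cov} with $\varrho=Nm$.

Define
\[
\cC_i(y_0)=\tfrac12\av{\av{\det(\delta G_i,\delta H_i)}},
\]
where the double bracket averages over two independent points. We have
\[
\det(\delta G_i,\delta H_i)=\delta a_i\,\delta k_i-\delta h_i\,\delta e_i+\delta\lambda_i\,(h_i\,\delta a_i-a_i\,\delta h_i),
\]
with $h_i$ and $a_i$ evaluated at the second point. The last term is harmless by \eqref{diffs}. Hence $\cC_i-Q_i$ is harmless. Also $|\delta U|\lesssim|\delta a|+|\delta b|+d/L$. So Lemma \ref{lem:moment} yields
\begin{equation}\label{lower}
c\,\av{\av{|\delta U|^4}}\le c_*\cC_1+c_*^{-1}\cC_2+C(N^5+Nm)+\text{harmless terms}.
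\end{equation}

\medskip\noindent\underline{Step 3: an integrated upper bound.}
Drop the index $i$. The averaging kernel depends smoothly on $V_0$ and on $(y-y_0)/r$. By Fubini's theorem,
\[
\int\zeta\,\cC\,dy_0=\fint_{|\xi|\le Cr}\int Z(y,\xi)\det(\delta_\xi G,\delta_\xi H)\,dy\,d\xi,
\]
where $Z$ has compact support and
\[
|Z|\lesssim\zeta+C_\zeta r,\qquad|\nabla_yZ|\lesssim\zeta d/R+C_\zeta .
\]

Fix $\xi$ and let $p(y)=\int_0^1\det(G(y+s\xi),\xi)\,ds$. Direct differentiation, justified by mollifying $G$, shows that for every vector $W$,
\[
W\cdot\nabla p=\det(\delta_\xi G,W)-\det(\xi,W)\int_0^1\dv G(y+s\xi)\,ds .
\]
In particular $p$ has a Lipschitz representative with $|\nabla p|\lesssim1$. Take $W=\delta_\xi H$ and integrate by parts:
\begin{align*}
\int Z\det(\delta_\xi G,\delta_\xi H)={}&\int Z\det(\xi,\delta_\xi H)\int_0^1\dv G(y+s\xi)\,ds\,dy\\
&-\int p\,\delta_\xi H\cdot\nabla Z\,dy-\int\delta_{-\xi}(Zp)\,d(\dv H).
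\end{align*}
By \eqref{diffs} and \eqref{divs}, the first two integrands are $\zeta$ times harmless terms, up to a contribution $o(r)$.

In the third integral we split $\dv H$ as in \eqref{divs}. The part bounded by $d^3/R$ is again harmless up to $o(r)$, because $|\delta_{-\xi}p|$ is at most $Cr$ times an average of $|\delta G|$, and $|\delta_{-\xi}Z|\lesssim\zeta d/L+C_\zeta r$. For the part bounded by $\mu$, note that $\fint_{B_r(y)}|p|\lesssim r\fint_{B_{Cr}(y)}d$. Together with $|\nabla p|\lesssim1$, this gives
\[
|p(y)|+|p(y-\xi)|\lesssim r\Big(\fint_{B_{Cr}(y)}d\Big)^{1/3}\lesssim r\,\omega_r(y)\qquad\text{at every point }y .
\]
Thus $|\int\zeta\,\cC_i|$ is bounded by \eqref{harmless} plus $Cr\int\zeta\omega_r\,d\mu$.

\medskip\noindent\underline{Step 4: conclusion.}
Integrate \eqref{lower} against $\zeta$. By \eqref{doubling}, the left side controls $D_4(r)$ up to $o(r)$. Moreover $\int\zeta N^5\lesssim D_5(R)+o(r)$, and $\int\zeta Nm\lesssim r\int\zeta\omega_r\,d\mu+o(r)$. We finish by choosing $\varepsilon$ small in \eqref{harmless}.
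\end{proof}

It remains to absorb the quintic term. Under $(\cH1)$ we simply have $D_5\le\operatorname{diam}(K)D_4$. Under $(\cH2)$ we enlarge $E$.

\begin{lemma}\label{lem:quintic}
Assume $(\cH2)$ and let $\delta>0$ be rational. If $E$ contains a suitable finite subset of $\cT$, then
\[
D_5(r)\le C\delta D_4(r)+C_\delta r\int\zeta(y)\min\Big\{1,\frac{\mu(B_{C_\delta r}(y))}r\Big\}d\mu(y)+o(r),
\]
with $C$ independent of $\delta$.
\end{lemma}

\begin{proof}
Fix $y$, let $\bar U$ be the mean of $U$ on $B_{2r}(y)$, and let $M=\fint_{B_{2r}(y)}|U-\bar U|^4$. We include in $E$ the triples for all consecutive levels in $\delta\mathbb Z$. Take the one with $w(\bar U)+\delta\le v<w(\bar U)+2\delta$ and $v'=v+\delta$. (If there is none, then $w\le w(\bar U)+3\delta$ on $\cR$.)

By Chebyshev's inequality, the means of $|\Phi^\flat(U)|$ and $|\Phi^\sharp(U)|$ on $B_{2r}(y)$ are at most $C_\delta M$. Multiply both fields by a cutoff and apply Lemma \ref{lem:bony}. By \eqref{triple}, the proportion of $B_r(y)$ on which $w(U)\ge w(\bar U)+4\delta$ is at most $C_\delta(M+\mu(B_{2r}(y))/r)^2$. The same holds for $-w$ and $\pm z$. Hence
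\[
\fint_{B_r(y)}|U-\bar U|^5\le C\delta M+C_\delta M^2+C_\delta\big(\mu(B_{2r}(y))/r\big)^2 .
\]

Now apply Lemma \ref{lem:rigid}(iii) with $\delta/C_\delta$ in place of $\delta$, and include the resulting pairs in $E$. Let $m=\mu(B_{Ar}(y))/r$. If $m$ is below a fixed threshold, then $C_\delta M^2\le\delta M$. Otherwise we use that $U$ is bounded. In both cases
\[
\fint_{B_r(y)}|U-\bar U|^5\le C\delta M+C_\delta\,m\min\{1,m\}.
\]
Integrate against $\zeta$, and use \eqref{doubling} and Fubini's theorem.
\end{proof}

Fix $L$ with $C_1L^{-1/3}\le\frac14$. Then choose $\operatorname{diam}K$ under $(\cH1)$, or $C\delta$ under $(\cH2)$, smaller than $(4C_1L)^{-1}$. This completes the choice of $K$ and $E$. The function $X(r)=D_4(r)/r$ satisfies
\begin{equation}\label{iterate}
X(r)\le\tfrac12X(Lr)+C\int\zeta\Big(\omega_r+\min\Big\{1,\frac{\mu(B_{Cr}(y))}r\Big\}\Big)d\mu+o(1)
\end{equation}
for $r$ below some $r_0$ which is independent of $U$. Since $X\le C_\zeta/r_0$ on $[r_0,Lr_0]$, iteration gives $X\le C_\zeta(1+\mu(\Omega'))$ for all small $r$. This proves (b). Taking the upper limit in \eqref{iterate} also gives
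\begin{equation}\label{limsup}
\limsup_{r\to0}D_4(r)/r\le C\int\zeta\,d\mu,
\end{equation}
with $C$ independent of $\zeta$.

\subsection{Proof of Theorem \ref{thm:main}(c)}

Let $\Phi$ be any pair on $K$. For $V\in K$, let $\Phi_V\in E$ be the sum of $\sum_iD^2\eta(V)(r_i,r_i)\Phi^i_V$ and the trivial pair which agrees with $\Phi$ to first order at $V$. Write $\Phi_V=\sum_jc_j(V)\Phi^{(j)}$. The remainder $\Psi_V=\Phi-\Phi_V$ is $O(|U-V|^3)$.

Let $T$ be the third derivative at $V$ of the entropy of $\Psi_V$. Differentiating the identity $D^2\eta(r_1,r_2)=0$ for this entropy gives $T(\cdot,r_1,r_2)=0$. Hence $T=\sum_iT_i\,l_i\otimes l_i\otimes l_i$ for some scalars $T_i$. The pair $\partial_{V_m}\Psi_V$ belongs to $E$ and vanishes to second order at $V$. Its entropy has Hessian $-\sum_iT_i(l_i)_m\,l_i\otimes l_i$ there. Therefore
\[
(\partial_{V_m}\Psi_V)(U)=-\sum_iT_i(l_i)_m\frac{a_i^2}2\,(1,\lambda_i)+O(|U-V|^3).
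\]
All constants here are at most $C\|\Phi\|_{C^3}$.

Now let $V$ be the mollification of $U$ at scale $R$. By \eqref{moll},
\[
\sum_m(\partial_{V_m}\Psi_V)(U)\cdot\nabla V_m
=-\sum_iT_i\frac{a_i^2}2\,l_i\cdot(\partial_tV+\partial_xf(V))+O(d^4/R)=O(d^4/R).
\]
So $\mu_\Phi-\sum_jc_j(V)\mu_{\Phi^{(j)}}=\dv\Psi_V(U)+O(d^4/R)$. Test this with $\zeta\,g(V)$, where $\zeta\in C_c^\infty(\Omega)$ and $g$ is smooth:
\begin{equation}\label{chain}
\Big|\Big\langle\mu_\Phi-\sum_jc_j(V)\mu_{\Phi^{(j)}},\ \zeta g(V)\Big\rangle\Big|
\le C\|\Phi\|_{C^3}\|g\|_{C^1}\int\Big(|\zeta|\frac{d^4}R+|\nabla\zeta|d^3\Big)dy .
\end{equation}
Take $g=1$, let $R\to0$, and use \eqref{limsup} with the weight $|\zeta|$. We obtain $|\av{\mu_\Phi,\zeta}|\le C\|\Phi\|_{C^3}\int|\zeta|\,d\mu$, which is (c).

\section{Proof that the Hypotheses imply all entropy inequalities}\label{sec:sign}

We use two standard facts about a bounded field $F$ whose divergence is a Radon measure; see \cite[Section 3]{ACM}. First, $\dv F$ vanishes on $\cH^1$-null sets. Second, $F$ has a weak normal trace, bounded by $\|F\|_\infty$, on each side of a Lipschitz graph $\Gamma$. The restriction of $\dv F$ to $\Gamma$ is the difference of the two traces times $\cH^1$.

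\subsection{Proof of Theorem \ref{thm:main}(d)}

In view of (c), it suffices to prove the following.

\begin{lemma}\label{lem:trace}
Let $U\colon\Omega\to\cR$, and suppose $\mu_\Phi$ is a Radon measure for all $\Phi\in\cE$. Let $\Gamma$ be a Lipschitz graph with unit normal $\mathbf n$. Then $U$ has one-sided Lebesgue values $U_\pm$ at $\cH^1$-a.e.\ point of $\Gamma$. If $\Psi\colon\cR\to\R^2$ is continuous and $\dv\Psi(U)$ is a measure, its restriction to $\Gamma$ is $\mathbf n\cdot(\Psi(U_+)-\Psi(U_-))\,\cH^1$.
\end{lemma}

\begin{proof}
Take a countable, uniformly dense subset of $\cE$ which contains $\cT$. At $\cH^1$-a.e.\ $y\in\Gamma$ the graph has a tangent line, and for each $\Phi$ in this subset:
\begin{itemize}
\item $y$ is a Lebesgue point of the weak normal traces of $\Phi(U)$;
\item $|\mu_\Phi|(B_r(y))=O(r)$ and $|\mu_\Phi|(B_r(y)\setminus\Gamma)=o(r)$.
\end{itemize}
By Lemma \ref{lem:rigid}(i), the rescalings $U(y+r\,\cdot)$ are precompact. Let $U^\infty$ be a limit and let $H$ be the half-plane with inner normal $\mathbf n$. For every $\Phi\in\cE$, the field $\Phi(U^\infty)$ is divergence-free in $H$ and has a constant normal trace $\ell(\Phi)$. The functional $\ell$ is bounded for the uniform norm and does not depend on the subsequence.

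We check the hypothesis of Lemma \ref{lem:point}. If it fails, say for $w$, then Lemma \ref{lem:onesided} gives $F\in\cP^+(v,1)$ and $G\in\cP^-(v,1)$ with $\ell(F)\ne0$ and $\ell(G)\ne0$. Extend $F(U^\infty)$ outside $H$ by a constant forward vector with normal component $\ell(F)$. This is clearly possible unless $\mathbf n=(\pm1,0)$. In that case $\pm\ell(F)>0$, so it is possible too. Extend $G(U^\infty)$ in the same way.

Normalize the two stream functions to vanish at $0$. Then $\psi_G=\kappa\psi_F$ on $\partial H$, with $\kappa\ne0$. Each streamline of $\psi_F$ consists of a half-line outside $H$ and a half-curve inside $H$. By \eqref{stream}, $\psi_G$ is constant on almost every such half-curve. Hence $\psi_G=\kappa\psi_F$ a.e.\ on the subset of $H$ where $F(U^\infty)\ne0$, which has positive measure. On this set $\nabla\psi_G=0$ and $\nabla\psi_F\ne0$, a contradiction.

By Lemma \ref{lem:point}, and by testing with constants, $\ell(\Phi)=\mathbf n\cdot\Phi(U_+)$ for some $U_+\in\cR$. The map equal to $U^\infty$ in $H$ and to $U_+$ outside $H$ has no entropy production. By Lemma \ref{lem:rigid}(ii), $U^\infty=U_+$ in $H$. This holds for every limit $U^\infty$, so $U_+$ is a one-sided Lebesgue value. The other side is treated in the same way. Finally, the weak normal traces of $\Psi(U)$ must be $\mathbf n\cdot\Psi(U_\pm)$.
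\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(e)}

By (c) and separability, for $\mu$-a.e.\ $y$ there is a linear functional $\ell_y$ on the pairs on $K$ such that
\[
\mu_\Phi=\ell_y(\Phi)\,\mu,\qquad|\ell_y(\Phi)|\le C\|\Phi\|_{C^3},\qquad\sum_j|\ell_y(\Phi^{(j)})|=1 .
\]
It vanishes on trivial pairs. Let
\[
J=\Big\{y\in\Omega:\ \limsup_{r\to0}\mu(B_r(y))/r>0\Big\}.
\]
We show that $\ell_y$ comes from a shock when $y\in J$, and then that $\mu(\Omega\setminus J)=0$.

\medskip\noindent\underline{Step 1: points of $J$.}
The set where the upper limit above is infinite is $\cH^1$-null, hence $\mu$-null. So for $\mu$-a.e.\ $y\in J$ this upper limit is finite, and $y$ is a $\mu$-Lebesgue point of all the densities $\ell_{\cdot}(\Phi)$. Fix such a point, write $\ell=\ell_y$, and blow up along radii which realize the upper limit. By Lemma \ref{lem:rigid}(i) we obtain $U^\infty\colon\R^2\to K$ and a nonzero Radon measure $\nu\ge0$ with
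\[
\dv\Phi(U^\infty)=\ell(\Phi)\,\nu\qquad\text{for all }\Phi .
\]
In particular $\ell$ is bounded for the uniform norm. We claim that $\nu$ is concentrated on countably many Lipschitz curves.

Since $U^\infty$ is not constant, $\ell\ne0$ on $\cE$ by Lemma \ref{lem:rigid}(ii). Since $\ell$ vanishes on constants, the conclusion of Lemma \ref{lem:point} fails. So, possibly after exchanging $w$ and $z$, there is a level $v$ such that $\ell$ is nonzero on both $\cE_v^+$ and $\cE_v^-$. By approximation of the data, there are $v_1<v_2$ such that $\ell$ is nonzero on both $\cE^+_{v_2}$ and $\cE^-_{v_1}$.

By Lemma \ref{lem:onesided}, choose $F_0\in\cP^+(v_1,1)$ and $G_0\in\cP^-(v_2,1)$ outside the kernel of $\ell$, and put
\[
\bar\Phi=(\bar\eta,\bar q)=\frac{F_0}{|\ell(F_0)|}+\frac{G_0}{|\ell(G_0)|}.
\]
Then $\bar\eta>0$ on $\cR$. For some $\varepsilon>0$,
\begin{equation}\label{speeds}
\bar q/\bar\eta\le\lambda_1-2\varepsilon\ \text{ on }\{w\ge v_2\},\qquad\bar q/\bar\eta\ge\lambda_1+2\varepsilon\ \text{ on }\{w\le v_1\}.
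\end{equation}
Choose $F\in\cP^+(v_2,\varepsilon)$ and $G\in\cP^-(v_1,\varepsilon)$ outside the kernel of $\ell$. In each of the couples $(F,G)$, $(F_0,G)$, $(F,G_0)$, the two members are nowhere both nonzero.

\smallskip\noindent\emph{Case 1: $\ell$ has the same sign on both members of one of these couples.} The claim follows from Lemma \ref{lem:cross}.

\smallskip\noindent\emph{Case 2: $\ell$ has one sign on $F,F_0$ and the other on $G,G_0$.} Then $\ell(\bar\Phi)=0$, so $\bar\Phi(U^\infty)$ has a stream function $\psi$. The map $\Lambda(t,x)=(\psi(t,x),t)$ is bi-Lipschitz on $\R^2$. It transports a field $(\eta,q)$ to the field
\[
\big(q-\eta\,\bar q/\bar\eta,\ \eta/\bar\eta\big)\circ\Lambda^{-1},
\]
and it transports the divergence to its push-forward. By \eqref{speeds}, the images of $F(U^\infty)$ and $-G(U^\infty)$ are forward. Their divergences are multiples of $\Lambda_\#\nu$ with the same sign. So the claim again follows from Lemma \ref{lem:cross}.

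\smallskip
Since $\nu$ vanishes on $\cH^1$-null sets, it charges some $C^1$ graph. Lemma \ref{lem:trace}, applied to $U^\infty$, gives $\ell(\Phi)=c\,\mathbf n\cdot(\Phi(U_+)-\Phi(U_-))$ for all $\Phi$, with $c>0$ and $U_\pm\in K$. The functional $\ell$ is nonzero and vanishes on trivial pairs. Therefore $U_+\ne U_-$, and $\mathbf n$ is parallel to $(-\sigma,1)$, where $(U_-,U_+,\sigma)$ is a shock. After exchanging $U_\pm$ if necessary,
\begin{equation}\label{shockform}
\ell_y(\Phi)=c(y)\,\cD_\Phi(U_-,U_+,\sigma),\quad c(y)>0,\qquad\text{for $\mu$-a.e. }y\in J .
\end{equation}

\medskip\noindent\underline{Step 2: points outside $J$.}
By (c) and Lemma \ref{lem:rigid}(iii), the mean oscillation of $U$ on $B_r(y)$ tends to $0$ for every $y\notin J$. So the integrand in \eqref{iterate} tends to $0$ outside $J$, and \eqref{limsup} improves to
\[
\limsup_{r\to0}D_4(r)/r\le C\int_J\zeta\,d\mu .
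\]
Along a sequence $R\to0$, the mollifications $V$ generate a Young measure $(\pi_y)$ with respect to $\mu$. Passing to the limit in \eqref{chain}, we get
\[
\Big|\int\zeta(y)\int g(V)\,\ell_y(\Phi-\Phi_V)\,d\pi_y(V)\,d\mu(y)\Big|\le C_{\Phi,g}\int_J|\zeta|\,d\mu .
\]
Hence the inner integral vanishes for $\mu$-a.e.\ $y\notin J$. Let $g$ and $\Phi$ run through countable dense sets. We find that $\ell_y(\Phi)=\ell_y(\Phi_V)$ for all $\Phi$ and all $V\in\spt\pi_y$. Select $\tilde U(y)\in\spt\pi_y$ in a Borel way, and put $m_i(y)=\ell_y(\Phi^i_{\tilde U(y)})$. Then
\begin{equation}\label{diffuse}
\ell_y(\Phi)=\sum_im_i(y)\,D^2\eta(\tilde U(y))(r_i,r_i)\qquad\text{for $\mu$-a.e. }y\notin J .
\end{equation}

\medskip\noindent\underline{Step 3: a $C^2$ bound.}
We claim that for $\mu$-a.e.\ $y$,
\begin{equation}\label{C2}
|\ell_y(\Phi)|\le C\|\Phi\|_{C^2(\cR)}\qquad\text{for all }\Phi\in\cE .
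\end{equation}
Outside $J$ this follows from \eqref{diffuse}. On $J$ we use \eqref{shockform}.

For a weak shock, \eqref{lax} gives $|\cD_\Phi|\lesssim\|\Phi\|_{C^2}|U_+-U_-|^3$. For the locally uniformly convex pair $\Phi^1_{U_-}+\Phi^2_{U_-}\in E$ it gives $|\cD|\gtrsim|U_+-U_-|^3$. So $c(y)\lesssim|U_+-U_-|^{-3}$, and \eqref{C2} follows.

The remaining shocks form a compact set. By Lemma \ref{lem:rigid}(ii), each of them has $\cD_\Phi\ne0$ for some $\Phi\in\cT$. By compactness, $c(y)$ is bounded on this set, and \eqref{C2} follows again.

\medskip\noindent\underline{Step 4: there is no production outside $J$.}
Let $I$ be the interior of $w(\cR)$. For $v\in I$, let $B_v$ be the pair given by \eqref{riemann} with $g(w)=\sinh\kappa(w-v)$, where $\kappa$ is large and fixed. As in Lemma \ref{lem:onesided}, its entropy is comparable to $g$, and its flux is $O(|g|)$. So the continuous maps
\[
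B_v^+=B_v\mathbf 1_{\{w>v\}},\qquad B_v^-=-B_v\mathbf 1_{\{w<v\}}
\]
define forward fields which are nowhere both nonzero.

For $\chi\in C^\infty_c(I)$, the pair $\Phi^\chi=\int\chi(v)B_v^+\,dv$ is smooth. Since $B_v$ vanishes on $\{w=v\}$, its entropy satisfies
\[
D^2\eta^\chi=\kappa P_0\,\chi(w)\,\nabla w\otimes\nabla w+\int_{v<w}\chi(v)\,D^2\eta_{B_v}\,dv,
\]
and $\|\Phi^\chi\|_{C^2}\lesssim\sup|\chi|$. By \eqref{C2}, $\ell_y(\Phi^\chi)=\int\chi\,d\tau_y$ for measures $\tau_y$ on $I$ of uniformly bounded mass. By \eqref{diffuse}, for $y\notin J$ the measure $\tau_y$ has an atom at $w(\tilde U(y))$ whose weight is a positive multiple of $m_1(y)$.

It follows that the distribution $\Theta=\dv_yB_v^+(U(y))$ on $I\times\Omega$ is the Radon measure $\tau_y(dv)\,\mu(dy)$. Mollifying in $y$ and using Fatou's lemma, we see that $\dv B_v^+(U)$ is a Radon measure for a.e.\ $v$, with local mass integrable in $v$. Hence $\Theta=dv\otimes\dv B^+_v(U)$.

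Let $A_v=\{y\notin J:w(\tilde U(y))=v\}$. These sets are disjoint, so $\mu(A_v)=0$ for a.e.\ $v$. By (c), $\dv B_v(U)$ then vanishes on $A_v$. In other words,
\[
\dv B_v^+(U)=\dv B_v^-(U)\qquad\text{on }A_v .
\]
By Lemma \ref{lem:cross}, this common measure is concentrated on countably many Lipschitz graphs. Outside $J$ the mean oscillation of $U$ vanishes, so the two traces of $U$ on these graphs agree there. Lemma \ref{lem:trace} now gives $|\dv B_v^+(U)|(A_v)=0$ for a.e.\ $v$.

Therefore $|\Theta|$ does not charge $\{(v,y):y\in A_v\}$. This means that $m_1=0$ $\mu$-a.e.\ outside $J$. In the same way $m_2=0$. Since $\ell_y\ne0$, \eqref{diffuse} shows that $\mu(\Omega\setminus J)=0$. Together with \eqref{shockform}, this proves (e). \qed

\subsection{Proof of Theorems \ref{thm:two} and \ref{thm:large}}

For Theorem \ref{thm:large}, let $\eta_j$ be the entropy of $\Phi^{(j)}$ plus a large multiple of $\eta_0$. A nonpositive distribution is a measure. So in both theorems $\mu_\Phi$ is a Radon measure for every $\Phi\in E$, and Theorem \ref{thm:main}(e) applies. The inequality for $\eta_0$ shows that, for $\mu$-a.e.\ $y$, the shock attached to $y$ has nonpositive dissipation for $\eta_0$.

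This shock is the endpoint of an arc $S$ along which $\sigma$ is strictly monotone. In Theorem \ref{thm:large} this is the Liu condition. In Theorem \ref{thm:two} the shock is weak. There the arc stays in $K$, because its curvature is bounded and so $|S-U_*|^2$ is convex along it when $K$ is small.

By \eqref{lax} and the strict convexity of $\eta_0$, the speed $\sigma$ is decreasing along the arc. By \eqref{lax} again, $\cD_\Phi\le0$ whenever $\eta$ is convex. Now (e) gives $\mu_\Phi\le0$. \qed

\section{Appendix}

We write $\|\cdot\|$ for the total mass of a measure.

\subsection{Transversal waves are almost uncorrelated}

Fix a smooth $\varphi\ge0$, supported in $[-1,1]$, with $\varphi(0)>0$ and $\int\varphi=1$. Let $\av{\cdot}$ and $\Cov$ refer to the weight $\varphi_1\varphi_2$, where $\varphi_i=\varphi(s_i)$.

\begin{lemma}\label{lem:trans}
Let $(A,A')$ and $(B',B)$ be bounded vector fields on $(-2,2)^2$ whose divergences are finite measures $\mu_A$ and $\mu_B$. Put
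\begin{align*}
X&=\|(A,A')\|_{L^{5/2}},&\varepsilon_A&=\|A'\|_{L^{5/3}}+\|\mu_A\|,\\
Y&=\|(B',B)\|_{L^{5/2}},&\varepsilon_B&=\|B'\|_{L^{5/3}}+\|\mu_B\|.
\end{align*}
Then $|\Cov(A,B)|\le C(X\varepsilon_B+Y\varepsilon_A)$.
\end{lemma}

\begin{proof}
By mollification we may assume that the fields are smooth on $Q=(-\frac32,\frac32)^2$. Let $F=(B',B)$, and define
\[
\psi(s)=-\fint_Q\int_0^1\det\big(F(s'+\tau(s-s')),\,s-s'\big)\,d\tau\,ds' .
\]
Write $\mathcal Ig(s)=\int_Q|g(s')|\,|s-s'|^{-1}ds'$. As in the proof of the Poincar\'e lemma,
\[
|\psi|\lesssim\mathcal IF,\qquad|\partial_1\psi-B|+|\partial_2\psi+B'|\lesssim\mathcal I\mu_B .
\]
Since $|s|^{-1}\in L^{5/3}_{\rm loc}$, we have $\|\psi\|_\infty\lesssim Y$ and $\|\partial_1\psi-B\|_{5/3}+\|\partial_2\psi\|_{5/3}\lesssim\varepsilon_B$.

Write $\simeq$ for equality up to $O(X\varepsilon_B+Y\varepsilon_A)$. Testing $\partial_1A+\partial_2A'=\mu_A$ with $\varphi_1\varphi_2\psi$ gives
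\[
\av{AB}\simeq-\int\psi\,\varphi_1'\varphi_2\,A .
\]
By Poincar\'e's inequality in $s_2$, we may replace $\psi$ here by $\bar\psi(s_1)=\int\psi\varphi_2\,ds_2$. The equation for $A$ also gives $\int A\varphi_2\,ds_2=\av A+O(\varepsilon_A)$, uniformly in $s_1$. Hence
\[
\av{AB}\simeq-\av A\int\bar\psi\,\varphi_1'\,ds_1=\av A\av{\partial_1\psi}\simeq\av A\av B .\qedhere
\]
\end{proof}

\subsection{An interaction estimate}

The next estimate is classical; see \cite{GP} and the references there.

\begin{lemma}\label{lem:bony}
Let $F=(\rho,j)$ and $\tilde F=(\tilde\rho,\tilde j)$ be compactly supported forward fields whose divergences are measures. Then $|\int\det(F,\tilde F)|\le2\|\dv F\|\,\|\dv\tilde F\|$.
\end{lemma}

\begin{proof}
We may assume that the fields are smooth. At every time, $\int\rho\,dx\le\|\dv F\|$, and similarly for $\tilde\rho$. Now integrate in time the identity
\[
\frac d{dt}\iint_{x<x'}\rho(x)\tilde\rho(x')=\int\det(F,\tilde F)\,dx+\iint_{x<x'}\big(\dv F(x)\,\tilde\rho(x')+\rho(x)\dv\tilde F(x')\big).\qedhere
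\]
\end{proof}

\subsection{The no-crossing lemma}

\begin{lemma}\label{lem:cross}
Let $F=(\rho,j)$ and $\tilde F=(\tilde\rho,\tilde j)$ be forward fields on an open set, whose divergences are Radon measures. Suppose $\rho\tilde\rho=0$ a.e. Then the measures $(\dv F)^+\wedge(\dv\tilde F)^+$ and $(\dv F)^-\wedge(\dv\tilde F)^-$ are concentrated on countably many Lipschitz graphs $x=h(t)$.
\end{lemma}

\begin{proof}
Multiplying by a cutoff, we may assume that the supports are compact. Choose Borel representatives with $\rho\tilde\rho\equiv0$, and let $A$ bound the speeds of both fields. By time reversal it suffices to treat the negative parts.

A compactly supported forward field has no nonzero divergence-free part $gF$ with $0\le g\le1$, as one sees by testing with $t$. So Smirnov's theorem \cite{Sm} (see also \cite{PS}) writes $F$ as a superposition of arcs with respect to a finite measure $\omega$, with no cancellation in $F$ or in $\dv F$. In our situation the arcs are $A$-Lipschitz graphs $x=\gamma(t)$ over compact intervals. Integrating the measure $dt$ on these graphs against $\omega$ gives $\rho\,dt\,dx$, and their final points are distributed according to $(\dv F)^-$. Let $\tilde\omega$ be the corresponding measure for $\tilde F$.

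We first show that almost no two arcs cross. If $\gamma-\tilde\gamma$ changes sign, then $|\{t:|\gamma-\tilde\gamma|<\varepsilon\}|\ge\varepsilon/A$ for all small $\varepsilon$. By Fatou's lemma, the $\omega\otimes\tilde\omega$-measure of the set of such couples is at most
\[
\liminf_{\varepsilon\to0}\frac A\varepsilon\int_{-\varepsilon}^\varepsilon\iint\rho(t,x)\,\tilde\rho(t,x+h)\,dt\,dx\,dh=2A\iint\rho\tilde\rho=0 .
\]

Fix a rational point $(t_0,x_0)$. Let $S$ be the support of the distribution of final points of those $F$-arcs which are defined at $t_0$ and satisfy $\gamma(t_0)<x_0$. Define $\tilde S$ in the same way from the $\tilde F$-arcs with $\tilde\gamma(t_0)>x_0$. Since the arcs do not cross,
\[
x-\tilde x\le A|t-\tilde t|\qquad\text{for all }(t,x)\in S,\ (\tilde t,\tilde x)\in\tilde S .
\]
Hence $S\cap\tilde S$ is contained in a Lipschitz graph. The same holds with left and right exchanged. This defines countably many graphs.

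Discard a null set of arcs, so that two properties hold. First, each arc used to define one of these supports ends in that support. Second, $\rho>0$ at a.e.\ time along each $F$-arc, and $\tilde\rho>0$ at a.e.\ time along each $\tilde F$-arc.

Almost every point for $(\dv F)^-\wedge(\dv\tilde F)^-$ is the final point of a remaining $F$-arc and of a remaining $\tilde F$-arc. Since $\rho\tilde\rho\equiv0$, these two arcs differ at some earlier time, so a rational point separates them. Their common final point therefore lies on one of the graphs.
\end{proof}

\end{document}
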